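\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dint}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\bd}{bd}

\begin{document}

\title{\bfseries Asymptotic normality for random polytopes\\ in arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
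\maketitle

\begin{abstract}\noindent
Central limit theorems and two-sided variance bounds are proved for the weighted volume and the face numbers of random polytopes in an arbitrary convex body in $\RR^d$, uniformly in the body. If $N$ is the order of the expected number of vertices, the Wasserstein and Kolmogorov distances to the Gaussian law are at most of order $N^{-1/2}$ for $d\leq3$, $N^{-1/2}\ln N$ for $d=4$ and $N^{-1/(d-2)}$ for $d\geq5$. Each of these rates is attained. The results carry over to spherical, hyperbolic and Hilbert geometries and to dual volumes. The main tool is a Hardy-type inequality for averages over Macbeath regions.
\end{abstract}

\section{Introduction and main results}

\subsection{Motivation and background}

Let $K\subset\RR^d$, $d\geq2$, be a convex body and let $K(n)=[X_1,\ldots,X_n]$ be the convex hull of $n$ independent uniform points in $K$. We write $|\cdot|$ for volume and $f_j$ for the number of $j$-dimensional faces. A cap is the intersection of $K$ with a closed half-space. If $v(x)$ is the least volume of a cap containing $x$, then $K_t=\{x\in K:v(x)\geq t\}$ is the floating body of $K$. For $|K|=1$ put
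\[
N=N(K,n):=n\,|K\setminus K_{1/n}|,
\]
and extend this definition to other volumes by dilating $K$. By the work of B\'ar\'any and Larman \cite{BL}, $N$ has the order of $\EE f_0(K(n))$ for every $K$. This order lies between $(\ln n)^{d-1}$, attained by polytopes, and $n^{(d-1)/(d+1)}$, attained by bodies of class $C_+^2$, that is, with a $C^2$ boundary of positive curvature.

Asymptotic normality of $|K(n)|$ and $f_j(K(n))$ is a long-standing conjecture, see \cite{Vu}. It has been confirmed in three situations. For $K$ of class $C_+^2$ it is due to Reitzner \cite{Reitzner} and Vu \cite{Vu}, and Lachi\`eze-Rey, Schulte and Yukich \cite{LSY} obtained the rate $N^{-1/2}$. Besau and Th\"ale \cite{BT} treated weighted volumes and non-uniform points in such bodies, with the Wasserstein rate $(\ln n)^{3+2/(d+1)}N^{-1/2}$, and deduced limit theorems in non-Euclidean geometries. For polytopes, B\'ar\'any and Reitzner \cite{BRPoisson} proved the rate $N^{-1/2+o(1)}$ in the Poisson model, see also \cite{GRT}. In the plane, Pardon \cite{Pardon1,Pardon2} dealt with all convex bodies, and Th\"ale \cite{Thaele} has recently obtained the uniform rate $N^{-1/2}$. The planar proofs use the cyclic order of directions, and the general case in dimensions $d\geq3$ is recorded as open in \cite{Thaele}.

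The situation for variances is similar. B\'ar\'any and Reitzner \cite{BRVariance} showed that for all convex bodies of volume one and all large $n$,
\begin{equation}\label{eq:BR}
\Var|K(n)|\geq c_d\,N/n^2\qquad\text{and}\qquad\Var f_j(K(n))\geq c_d\,N.
\end{equation}
Matching upper bounds are known for polytopes \cite{BRVariance}, in the plane \cite{BS,Pardon1,Pardon2} and under rolling ball conditions, see \cite{FG} and the references there.

In this paper we settle both questions for all convex bodies in all dimensions, and we determine the best uniform rate of convergence in terms of $N$. It is
\[
r_d(N):=\begin{cases}N^{-1/2},&d=2,3,\\ N^{-1/2}\ln N,&d=4,\\ N^{-1/(d-2)},&d\geq5.\end{cases}
\]
In particular, the rate $N^{-1/2}$ is not valid in general once $d\geq4$. To state the results, let $Z$ be a standard Gaussian random variable. We denote by $\Delta(F)$ the larger of the Wasserstein and the Kolmogorov distance between $(F-\EE F)/\sqrt{\Var F}$ and $Z$. Thus $\Delta(F_n)\to0$ implies that $F_n$ is asymptotically normal.

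Sections \ref{sec:nonE} and \ref{sec:dual} contain the results for non-Euclidean geometries and dual volumes. They follow from the main theorem, which is stated in Section \ref{sec:main}. The geometric and probabilistic tools are developed in Section \ref{sec:tools}, and the proofs are completed in Sections \ref{sec:proof} and \ref{sec:rest}.

\subsection{Central limit theorems in non-Euclidean geometries}\label{sec:nonE}

Let $K$ be a convex body in an open half-sphere of $\mathbb S^d$, in hyperbolic space $\mathbb H^d$, or in a Hilbert geometry. In the first two cases $\Vol_*$ is the Riemannian volume and $\overline K\subset\RR^d$ is the gnomonic image of $K$. In the third case $K=\overline K$ lies in the interior of the convex body defining the geometry, convex hulls are the affine ones, and $\Vol_*$ is the Busemann or the Holmes--Thompson volume. We refer to \cite{BT} for these notions.

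\begin{theorem}\label{thm:nonE}
Let $K_*(n)$ be the convex hull of $n$ independent points distributed in $K$ according to the normalized measure $\Vol_*$, and let $N=N(\overline K,n)$. There are constants $c,C>0$, independent of $n$, such that for all large $n$,
\[
cN/n^2\leq\Var\Vol_*(K_*(n))\leq CN/n^2\qquad\text{and}\qquad\Delta(\Vol_*(K_*(n)))\leq Cr_d(N).
\]
\end{theorem}

\subsection{Central limit theorems for dual volumes}\label{sec:dual}

For $j\in\{1,\ldots,d\}$, Lutwak's dual volume $\widetilde V_j(P)$ is a constant multiple of $\int_P\|x\|^{j-d}\,\dint x$.

\begin{theorem}\label{thm:dual}
Let $K\subset\RR^d$ be any convex body with $o\in\interior K$. Then the estimates of Theorem \ref{thm:nonE} hold for $\widetilde V_j(K(n))$ with $N=N(K,n)$.
\end{theorem}

\section{Central limit theorem for weighted Euclidean spaces}\label{sec:main}

Let $|K|=1$. For $\Lambda\geq1$ let $\cW_\Lambda(K)$ be the set of probability densities on $K$ with values in $[1/\Lambda,\Lambda]$. Given densities $\varphi$ and $\psi$, let $K_\varphi(n)$ be the convex hull of $n$ independent points with density $\varphi$, and put $\Psi(E)=\int_E\psi(x)\,\dint x$. The following is our main result.

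\begin{theorem}\label{thm:main}
For $d\geq2$ and $\Lambda\geq1$ there are $c,C,n_0>0$, depending only on $d$ and $\Lambda$, with the following property. Let $K\subset\RR^d$ be a convex body of volume one, let $n\geq n_0$, and let either
\begin{itemize}
\item[(a)] $F=n\Psi(K_\varphi(n))$ with $\varphi,\psi\in\cW_\Lambda(K)$, or
\item[(b)] $F=f_j(K(n))$ with $j\in\{0,\ldots,d-1\}$.
\end{itemize}
Then
\[
cN\leq\Var F\leq CN\qquad\text{and}\qquad\Delta(F)\leq Cr_d(N).
\]
In particular, $\Delta(F)\to0$ as $n\to\infty$, uniformly in $K$.
\end{theorem}

For the two classical types of bodies the rate is $N^{-1/2}$ in every dimension.

\begin{theorem}\label{thm:special}
In the setting of Theorem \ref{thm:main}, and with $C$ now also depending on $K$, we have $\Delta(F)\leq C(\ln n)^{-(d-1)/2}$ if $K$ is a polytope, and $\Delta(F)\leq Cn^{-(d-1)/(2(d+1))}$ if $K$ is of class $C_+^2$.
\end{theorem}

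The next result shows that $r_d$ cannot be improved in any dimension.

\begin{theorem}\label{thm:sharp}
In case (b) of Theorem \ref{thm:main}, both the Wasserstein and the Kolmogorov distance are at least $cN^{-1/2}$. If $d\geq4$ and $K$ is a cone over a $(d-1)$-dimensional ball, then $N$ is of order $n^{(d-2)/d}$, and for $F=|K(n)|$ both distances are of exact order $r_d(N)$.
\end{theorem}

For $d\leq3$ sharpness is thus shown by the face numbers. We do not prove a matching lower bound for the volume in these two dimensions.

Let $\cW(K)$ be the set of probability densities that are bounded away from zero on $K$ and bounded outside some convex body $L\subset\interior K$. This contains the class of weights used in \cite{BT}, where continuity near $\bd K$ is also required.

\begin{corollary}\label{cor:weights}
Case (a) of Theorems \ref{thm:main} and \ref{thm:special} remains true for $\varphi,\psi\in\cW(K)$, with constants depending on $K$, $\varphi$ and $\psi$.
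\end{corollary}

The boundary of the random polytope is governed by about $N$ caps of volume $1/n$. In a general body a single point may belong to very many of them, so there is no useful pointwise bound on the effect of adding a point. We control the overlap of the caps in the mean instead, by the operator inequality in Theorem \ref{thm:Hardy}. It yields moments of the overlap of all orders below $2+2/(d-2)$. Second moments suffice for the variance, whereas third moments can fail from $d=4$ on. This explains the form of $r_d$.

\section{Geometric and probabilistic tools}\label{sec:tools}

We write $a\lesssim b$ if $a\leq Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Unless stated otherwise, the constants $c,C$ depend only on $d$, $\Lambda$ and the parameters $\lambda,p,q$ below. The volume of a section is taken in its own dimension. The classical facts on convex bodies that we use can be found in \cite{Schneider}.

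\subsection{Floating bodies and geometric lemmas}

Here $d\geq1$ is allowed. From \cite{BL}, see also \cite{BaranySurvey}, we take that for $|K|=1$, $t\leq t_0(d)$ and $a\geq1$,
\begin{equation}\label{eq:BL}
t(\ln(1/t))^{d-1}\lesssim|K\setminus K_t|\lesssim t^{2/(d+1)}\qquad\text{and}\qquad|K\setminus K_{at}|\lesssim a^d|K\setminus K_t|.
\end{equation}
For $y\in K$ let $M(y):=(K-y)\cap(y-K)$ be the Macbeath region at $y$, translated to the origin, and put $m(y):=|M(y)|$. We write $M_L$ and $m_L$ if $K$ is replaced by another body $L$. By symmetry, a half-space containing $y$ contains at least half of $y+M(y)$. Hence
\begin{equation}\label{eq:half}
m(y)\leq2|Q|\qquad\text{for every cap }Q\ni y.
\end{equation}
For $\lambda\geq1$ define
\[
R_\lambda(y):=\{x\in K:y+(y-x)/\lambda\in K\}\subset y+\lambda M(y).
\]
For $x\in K$, convexity gives
\begin{equation}\label{eq:R}
x\in R_\lambda(y)\iff y\in x+\tfrac{\lambda}{1+\lambda}(K-x)\ \Longrightarrow\ M(x)\subset(1+\lambda)M(y).
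\end{equation}
The \emph{core} $Q^*$ of a compact convex set $Q$ is its image under the homothety with ratio $1/2$ centred at its centroid. We fix $\lambda\geq2d+1$ and put $\lambda':=d+(d+1)\lambda$. Parts (a) and (b) of the next lemma are variants of facts from \cite{ELR,BL}. The function $G$ in the proof of (c) is the universal barrier of \cite{NN}.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] If $Q\subset K$ is compact and convex and $y\in Q^*$, then $Q\subset R_\lambda(y)$.
\item[(b)] For $y\in\interior K$ let $b(y)$ be the centroid of the polar body $(K-y)^\circ$. Then the cap $Q(y):=\{x\in K:b(y)\cdot(y-x)\leq\lambda\}$ satisfies $R_\lambda(y)\subset Q(y)\subset R_{\lambda'}(y)$.
\item[(c)] For $\varrho>0$, the integral of $m^{-2}$ over $\{y:y+\varrho B_2^d\subset K\}$ is $\lesssim\varrho^{-d}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let the centroid of $Q$ be $o$, so that $-Q\subset dQ$. For $x\in Q$ and $y\in\frac12Q$ we get $y+(y-x)/\lambda\in(\frac12+\frac{1+2d}{2\lambda})Q\subset Q$.

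(b) Put $P=(K-y)^\circ$ and $b=b(y)$. The first inclusion holds because $b\in P$. For $u\in P$ we have $b-(u-b)/d\in P$. Thus every $x\in Q(y)$ satisfies $u\cdot(y-x)\leq d+(d+1)\,b\cdot(y-x)\leq\lambda'$. Hence $(y-x)/\lambda'\in P^\circ=K-y$.

(c) Let $G(y):=\ln\int_{\RR^d}e^{u\cdot y-h_K(u)}\,\dint u=\ln(d!\,|P|)$, where $h_K$ is the support function. The gradient and the Hessian of $G$ are the mean and the covariance matrix of the probability density $e^{-h_{K-y}}/(d!\,|P|)$. The mean is $(d+1)b(y)$, which has norm at most $(d+1)/\varrho$ on the set in question. Since the density is bounded by $1/|P|$, Chebyshev's inequality gives $\det\nabla^2G(y)\gtrsim|P|^2$. As $M(y)^\circ=[P\cup-P]\subset P-P$, the Rogers--Shephard inequality and John's theorem give $|P|\gtrsim|M(y)^\circ|\gtrsim1/m(y)$. It remains to change variables by the injective map $\nabla G$.
\end{proof}

By \eqref{eq:half} and (b) we have $v\asymp m$. Therefore \eqref{eq:BL} and scaling show that for every convex body and all $t>0$,
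\begin{equation}\label{eq:wet}
|\{m\leq t\}|\lesssim|K|^{(d-1)/(d+1)}\,t^{2/(d+1)}.
\end{equation}

\subsection{Averages over Macbeath regions}

For functions $h$ on $K$ and $y\in\interior K$ define
\[
Ah(y):=\frac1{m(y)}\int_{R_\lambda(y)}h(x)\,\dint x,\qquad\text{and put}\qquad q_d:=2-\frac2d.
\]

\begin{theorem}\label{thm:Hardy}
Let $K\subset\RR^d$ be any convex body. If $q>\max\{1,q_d\}$, then $\|Ah\|_{L^q(K)}\lesssim\|h\|_{L^q(K)}$. If $d\geq3$, then for all measurable $E,E'\subset K$,
\begin{equation}\label{eq:restricted}
\int_{E'}A\one_E(y)\,\dint y\lesssim|E|^{1/q_d}\,|E'|^{1-1/q_d}.
\end{equation}
\end{theorem}

The proof is by induction on $d$ and needs two lemmas. The first one combines a volume estimate in $K$ with one in the polar body, an idea used to count Macbeath regions in \cite{AAFM}.

\begin{lemma}\label{lem:count}
For $d\geq3$, $z\in\interior K$ and $T\geq1$,
\[
|\{y\in K:z\in R_{\lambda'}(y),\ m(y)\leq Tm(z)\}|\lesssim T^{q_d}\,m(z).
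\]
For $d=2$ the same holds with an additional factor $\ln(2T)$.
\end{lemma}

\begin{proof}
By affine invariance and John's theorem we may assume that $z=o$ and $B_2^d\subset M(o)\subset\sqrt d\,B_2^d$, so that $m(z)\asymp1$. Let $y$ belong to the set in question. By \eqref{eq:R}, $y\in\frac{\lambda'}{1+\lambda'}K$. Thus $\pm y/\lambda'\in M(y)$ and $y+\varrho B_2^d\subset K$ with $\varrho=1/(1+\lambda')$. The points with $\|y\|_\infty\leq1$ contribute at most $2^d$. The remaining points split into $2d$ cases of the same kind, and we treat the case $y_d=\|y\|_\infty=r>1$.

Put $L:=K\cap\{x_d=r\}\cap[-2r,2r]^d$. Then $|L|\lesssim r^{d-1}$, and $L$ contains the $(d-1)$-dimensional ball of radius $\varrho$ around $y$. Since $M(y)$ contains $M_L(y)$ and $y/\lambda'$, we have $m(y)\gtrsim r\,m_L(y)$. Therefore $m_L(y)\lesssim T/r$. We apply \eqref{eq:wet} and Lemma \ref{lem:basic}(c) to $L$. They show that, for fixed $r$, these points $y$ form a set of $(d-1)$-dimensional volume
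\[
\lesssim\min\big\{r^{(d-1)(d-2)/d}(T/r)^{2/d},\ (T/r)^2\big\}=\min\big\{r^{d-3}T^{2/d},\ T^2r^{-2}\big\}.
\]
Integrate the first bound over $1<r\leq T^{2/d}$ and the second over $r>T^{2/d}$.
\end{proof}

For a convex body $Q\subset\RR^d$, $d\geq2$, write $Q^s:=Q\cap\{x_d=s\}$. The \emph{spine} $Q^\flat$ is the union of the cores $(Q^s)^*$ of all sections that meet $\interior Q$.

\begin{lemma}\label{lem:spine}
For all $t>0$ we have $|\{z\in Q^\flat:m_Q(z)\leq t\}|\lesssim t$.
\end{lemma}

\begin{proof}
Let $p_0,p_1\in Q$ have minimal and maximal last coordinates $s_0,s_1$. Let $z\in(Q^s)^*$ and assume that $s-s_0\leq s_1-s$, the other case being symmetric. Let $p\in Q^s$ be the point of the segment $[p_0,p_1]$ at height $s$. Then $p-p_0\in M_Q(p)$. By Lemma \ref{lem:basic}(a) and \eqref{eq:R}, applied in $Q$, the set $(1+\lambda)M_Q(z)$ contains both $Q^s-z$ and $M_Q(p)$. Hence $m_Q(z)\gtrsim(s-s_0)|Q^s|$.

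For $s'\in[s_0,s]$, the section $Q^s$ contains a homothetic copy of $Q^{s'}$ with centre $p_1$ and ratio at least $1/2$. It follows that
\[
|Q\cap\{x_d\leq s\}|\leq2^{d-1}(s-s_0)|Q^s|\lesssim m_Q(z).
\]
So the set in the lemma is covered by a lower and an upper cap of $Q$, each of volume $\lesssim t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hardy}]
Let $h\geq0$. For $d=1$, $Ah$ is at most $\lambda$ times the Hardy--Littlewood maximal function, which gives the claim. Let $d\geq2$, and let $A'$ be the operator that acts on each section $K^s$ as the averaging operator of that section, with the same $\lambda$. By induction and Fubini's theorem, $A'$ is bounded on $L^q(K)$ for $q>\max\{1,q_{d-1}\}$.

\emph{Step 1 -- factorization.} Let $Q=Q(y)$ and $z\in(Q^s)^*$. The set $Q^s$ is a cap of $K^s$. Lemma \ref{lem:basic}(a) and \eqref{eq:half}, applied in $K^s$, give
\[
\int_{Q^s}h\leq m_{K^s}(z)\,A'h(z)\leq2|Q^s|\,A'h(z).
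\]
We average over $z\in(Q^s)^*$, a set of volume $2^{1-d}|Q^s|$, and integrate over $s$. Since $R_\lambda(y)\subset Q(y)$, this yields
\[
Ah\leq2^d\,SA'h,\qquad\text{where}\qquad Sh(y):=\frac1{m(y)}\int_{Q(y)^\flat}h(z)\,\dint z.
\]

\emph{Step 2 -- dyadic pieces.} Let $S_j$ be the part of $S$ in which the integration is restricted to $2^j\leq m(y)/m(z)<2^{j+1}$. As $Q(y)\subset R_{\lambda'}(y)$, \eqref{eq:R} shows that $S_j=0$ for $j<-C$. Lemma \ref{lem:spine} with $m\geq m_Q$, and Lemma \ref{lem:count}, give respectively
\[
\|S_j\|_{L^\infty\to L^\infty}\lesssim2^{-j}\qquad\text{and}\qquad\|S_j\|_{L^1\to L^1}\lesssim2^{j(q_d-1)}.
\]
By interpolation, $\|S_j\|_{L^q\to L^q}\lesssim2^{j(q_d/q-1)}$. For $d=2$ the last two bounds carry an extra factor $1+|j|$. The norms are summable if $q>q_d$, which proves the first claim.

\emph{Step 3 -- the endpoint.} We use Bourgain's summation argument \cite{Bourgain}. For $d\geq3$ fix $q$ with $\max\{1,q_{d-1}\}<q<q_d$. Since $A'\one_E\lesssim1$ and $\|A'\one_E\|_{L^q}\lesssim|E|^{1/q}$,
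\[
\int_{E'}S_jA'\one_E\lesssim\min\big\{2^{-j}|E'|,\ 2^{j(q_d/q-1)}|E|^{1/q}|E'|^{1-1/q}\big\}.
\]
The first term decreases and the second increases geometrically in $j$. Both equal the right-hand side of \eqref{eq:restricted} when $2^j=(|E'|/|E|)^{1/q_d}$. Summation over $j$ completes the proof.
\end{proof}

\subsection{Stein's method for normal approximation}\label{sec:Stein}

We need a bound of second-order Poincar\'e type, in the spirit of \cite{Chatterjee,LP,LPS}, in which $L^2$ estimates and a truncated third moment suffice. Its proof also draws on the concentration inequality approach \cite{CS} and on Tikhomirov's differential equation for the characteristic function \cite{Tikhomirov}.

Let $X_1,\ldots,X_n$, $n\geq4$, be independent with law $\mu$, and put $\nu:=n\mu$. Let $f$ be a measurable function of finite point configurations and $F=f(X_1,\ldots,X_n)$. Write $D_xf(\eta):=f(\eta\cup x)-f(\eta)$ and $D_{x,y}:=D_xD_y$. We call $\eta$ \emph{admissible} if it consists of between $n-3$ and $n$ independent points with law $\mu$ and at most two deterministic points. We assume that $g$ and $k$ are measurable functions with $k(x,y)\leq g(x)$ and
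\begin{equation}\label{eq:envelope}
\|D_xf(\eta)\|_4\leq g(x),\qquad\|D_{x,y}f(\eta)\|_4\leq k(x,y)
\end{equation}
for all admissible $\eta$, for $\mu$-almost all choices of $x$, $y$ and the deterministic points. Here $\|\cdot\|_4$ is the $L^4(\PP)$-norm. Finally, put $\cK h(y):=\int k(x,y)h(x)\,\nu(\dint x)$.

\begin{theorem}\label{thm:Stein}
Let $\EE F=0$, $\EE F^2=1$ and $n^{-1/2}\leq\eps\leq1$. Suppose that $\int g^2\,\dint\nu\leq\alpha$ and that $\cK$ has norm at most $\alpha\eps$ on $L^2(\nu)$. Then, with a constant depending only on $\alpha$,
\[
\Delta(F)\lesssim\eps+\int\min\{g^2,g^3\}\,\dint\nu.
\]
\end{theorem}

\begin{proof}
In this proof constants depend only on $\alpha$. Put $\bar g:=\int g\,\dint\mu\lesssim n^{-1/2}$.

\emph{Step 1 -- an identity.} Let $X_{\neg i}$ be the sample without $X_i$, and define
\begin{align*}
u_i(x)&:=D_xf(X_{\neg i}),&\bar u_i(x)&:=\EE[u_i(x)\,|\,X_1,\ldots,X_{i-1}],\\
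\delta_i(x)&:=u_i(x)-u_i(X_i),&w_i(x)&:=\bar u_i(x)-\textstyle\int\bar u_i\,\dint\mu.
\end{align*}
Then $F=\sum_iw_i(X_i)$ is the martingale decomposition of $F$, and $F+\delta_i(x)$ is the value of $F$ after $X_i$ is replaced by $x$. Since $\int w_i\,\dint\mu=0$, every Lipschitz function $h$ satisfies
\begin{equation}\label{eq:identity}
\EE[Fh(F)]=\EE\sum_i\int w_i\,\big(h(F+\delta_i)-h(F)\big)\,\dint\mu.
\end{equation}
For a Lipschitz function $\theta:\RR\to\mathbb C$ with $\theta(0)=0$ put
\[
T[\theta]:=\sum_i\int w_i\,\theta(\delta_i)\,\dint\mu,\qquad U[\theta]:=\sum_i\int|w_i|\,\theta(\delta_i)\,\dint\mu.
\]
By \eqref{eq:identity}, $\EE T[\mathrm{id}]=1$. Let $\chi(s):=\min\{|s|,s^2\}$. Conditioning on $X_i$ and using H\"older's inequality, we get $\EE U[|\cdot|]\lesssim1$ and
\[
\EE U[\chi]\leq n\iint(g(x)+\bar g)\,\chi(g(x)+g(y))\,\mu(\dint x)\mu(\dint y)\lesssim\int g\,\chi(g)\,\dint\nu.
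\]
The last step uses $\chi(a+b)\leq4\chi(a)+4\chi(b)$ and $\bar g\int\chi(g)\,\dint\mu\leq\int g\,\chi(g)\,\dint\mu$. It thus suffices to prove $\Delta(F)\lesssim\ell:=\eps+\EE U[\chi]$. As $\Delta(F)\leq2$, we may assume that $\ell\leq1/4$.

\emph{Step 2 -- a variance estimate.} We claim that
\begin{equation}\label{eq:varT}
\Var T[\theta]+\Var U[\theta]\lesssim\eps^2\Lip(\theta)^2.
\end{equation}
Let $\Lip(\theta)=1$. For $j\neq i$ define $w_i^j$ and $\delta_i^j$ like $w_i$ and $\delta_i$, but with $X_j$ deleted from the argument of $f$. If $j>i$, we take $w_i^j:=w_i$ instead. These functions do not depend on $X_j$. Put
\[
Y_{ij}:=\int\big(w_i\theta(\delta_i)-w_i^j\theta(\delta_i^j)\big)\,\dint\mu\quad(i\neq j),\qquad Y_{jj}:=\int w_j\theta(\delta_j)\,\dint\mu.
\]
The Efron--Stein inequality gives $\Var T[\theta]\leq\sum_j\EE|\sum_iY_{ij}|^2$. Condition on $X_i$, $X_j$ and one further point $X_l$. By \eqref{eq:envelope} and Jensen's inequality, the conditional $L^4$-norms satisfy
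\begin{align*}
\|w_i(x)\|_4,\ \|w_i^j(x)\|_4&\leq g(x)+\bar g,&\|w_i(x)-w_i^j(x)\|_4&\leq k(x,X_j)+\cK1(X_j)/n,\\
\|\delta_i(x)\|_4&\leq g(x)+g(X_i),&\|\delta_i(x)-\delta_i^j(x)\|_4&\leq k(x,X_j)+k(X_i,X_j).
\end{align*}
Hence the conditional $L^2$-norm of $Y_{ij}$ is at most $H_{ij}$, where
\begin{align*}
H_{ij}&:=\tfrac2n\big(\cK g(X_j)+(\bar g+g(X_i))\,\cK1(X_j)\big)+2\bar g\,k(X_i,X_j)\qquad(i\neq j),\\
H_{jj}&:=\textstyle\int g^2\,\dint\mu+\bar g^2+2\bar g\,g(X_j).
\end{align*}
By the conditional Cauchy--Schwarz inequality, $\EE|Y_{ij}Y_{lj}|\leq\EE[H_{ij}H_{lj}]$. Given $X_j$, the variables $H_{ij}$, $i\neq j$, are independent and identically distributed. Therefore
\[
\Var T[\theta]\lesssim n\,\EE\big(n\EE[H_{12}\,|\,X_2]\big)^2+n^2\EE H_{12}^2+n\EE H_{11}^2.
\]
With $\|\cdot\|$ the norm of $L^2(\nu)$, we have $\|\cK g\|\lesssim\eps$ and $\|\cK1\|\lesssim\eps\sqrt n$. The first term equals $\|2\cK g+6\bar g\,\cK1\|^2\lesssim\eps^2$. Since $k(x,y)^2\leq k(x,y)g(x)$, the second term is
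\[
\lesssim n^{-1}\|\cK g\|^2+n^{-1}\|\cK1\|^2\int g^2\,\dint\mu+\bar g^2\int\cK g\,\dint\nu\lesssim\eps^2/n+\eps n^{-1/2}\lesssim\eps^2.
\]
The third term is $\lesssim1/n\leq\eps^2$. The same argument applies to $U[\theta]$, and \eqref{eq:varT} follows.

\emph{Step 3 -- the Wasserstein distance.} By \eqref{eq:identity} and \eqref{eq:varT}, if $|h'|\leq1$, then
\begin{equation}\label{eq:SteinBound}
|\EE[h'(F)-Fh(F)]|\leq C\eps+\EE\sum_i\int|w_i|\,\big|h(F+\delta_i)-h(F)-\delta_ih'(F)\big|\,\dint\mu.
\end{equation}
For $1$-Lipschitz test functions, the solution of Stein's equation satisfies $|h'|\leq1$ and $|h''|\leq2$, see \cite[Chapter 2]{CGS}. The last term in \eqref{eq:SteinBound} is then at most $2\EE U[\chi]$, as required.

\emph{Step 4 -- the characteristic function.} For $t\geq0$ let $\phi(t):=\EE e^{\ii tF}$, $\tau(t):=\EE T[e^{\ii t\,\cdot}-1]$ and $\Theta(t):=\ii\int_0^t\tau(s)\,\dint s$. From \eqref{eq:identity}, \eqref{eq:varT} and $|e^{\ii ts}-1-\ii ts|\leq2t\max\{1,t\}\chi(s)$ we obtain
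\begin{equation}\label{eq:ODE}
|\phi'(t)-\ii\tau(t)\phi(t)|\lesssim\eps t,\qquad|\ii\tau(t)+t|\leq2t\max\{1,t\}\,\ell.
\end{equation}
For $t\leq1/(4\ell)$ this gives $\operatorname{Re}(\ii\tau(t))\leq-t/2$. By variation of constants,
\begin{equation}\label{eq:phi}
|\phi(t)-e^{\Theta(t)}|\lesssim\eps\int_0^ts\,e^{-(t^2-s^2)/4}\,\dint s\leq2\eps\qquad\text{and}\qquad|e^{\Theta(t)}|\leq e^{-t^2/4}.
\end{equation}
Esseen's concentration inequality \cite[Chapter 1]{Petrov} now shows that, for all $z\in\RR$ and $a\geq4\ell$,
\begin{equation}\label{eq:conc}
\PP(|F-z|\leq a)\lesssim a\int_0^{1/a}|\phi(t)|\,\dint t\lesssim a.
\end{equation}

\emph{Step 5 -- the Kolmogorov distance.} Let $h$ be the bounded solution of $h'(x)-xh(x)=\one\{x\leq z\}-\PP(Z\leq z)$. Then $|h|,|h'|\leq1$, see \cite[Chapter 2]{CGS}, and the equation implies
\[
|h(x+s)-h(x)-sh'(x)|\leq2(|x|+1)\chi(s)+|s|\,\one\{|x-z|\leq|s|\}.
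\]
By \eqref{eq:varT}, the first summand contributes $2\EE[(|F|+1)U[\chi]]\lesssim\ell$ to \eqref{eq:SteinBound}. Let $a_l:=2^{l+2}\ell$, where $l\geq0$ runs through the integers with $a_l\leq1$. Put $\theta_0(s):=|s|$ and $\theta_l(s):=2(|s|-a_l/4)_+$ for $l\geq1$. Distinguishing the dyadic size of $|x-z|$, we find
\[
|s|\,\one\{|x-z|\leq|s|\}\leq2\chi(s)+\sum_l\theta_l(s)\,\one\{|x-z|\leq a_l\}.
\]
By \eqref{eq:varT} and \eqref{eq:conc},
\[
\EE\big[U[\theta_l]\,\one\{|F-z|\leq a_l\}\big]\lesssim a_l\,\EE U[\theta_l]+\eps\sqrt{a_l}.
\]
The sum over $l$ is $\lesssim\ell$, because $\EE U[\theta_0]\lesssim1$, $\sum_{l\geq1}a_l\theta_l\lesssim\chi$ and $\sum_l\sqrt{a_l}\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We take $\lambda=2d+1$ and write $R(y)=R_\lambda(y)$. Let $\mu$ be the law of the points and $\nu=n\mu$. In case (a) put $f(\eta)=n\Psi([\eta])$, and in case (b) put $f(\eta)=f_j([\eta])$. We assume that $n$ is large and that all configurations are in general position, which excludes only null sets.

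\subsection{Bounding the difference operators}

\begin{lemma}\label{lem:diff}
There are constants $c_1,C_1>0$ such that \eqref{eq:envelope} holds with
\[
k(x,x'):=C_1n\int_Ke^{-c_1nm(y)}\,\one\{x,x'\in R(y)\}\,\dint y\qquad\text{and}\qquad g(x):=k(x,x).
\]
\end{lemma}

\begin{proof}
\emph{Step 1 -- an empty cap.} Let $\Sigma$ be a non-empty set of at most $d$ points. Say that a closed half-space $H$ \emph{exposes} $\Sigma$ in $\eta$ if $\Sigma\subset\bd H$ and $H\cap\eta=\Sigma$. Let $J_\Sigma(\eta)$ be the indicator that such an $H$ exists, that is, that $\Sigma$ is the vertex set of a face of $[\eta]$. We claim that if $D_{x,x'}J_\Sigma(\eta)\neq0$, then some closed half-space contains $\Sigma\cup\{x,x'\}$ and has no point of $\eta$ in its interior. We claim the same, with $x'=x$, if $D_xJ_\Sigma(\eta)\neq0$.

For the first-order operator, take a half-space exposing $\Sigma$ in $\eta\cup x$ if $x\in\Sigma$. Otherwise, take one exposing $\Sigma$ in $\eta$; it must contain $x$. For the second-order operator and $x\in\Sigma$, we have $D_{x,x'}J_\Sigma(\eta)=D_{x'}J_\Sigma(\eta\cup x)$, and the first-order statement applies. The case $x'\in\Sigma$ is symmetric.

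It remains to consider $\Sigma\subset\eta$ with $J_\Sigma(\eta)=1$. The inner normals of the half-spaces exposing $\Sigma$ in $\eta$ form a non-empty convex set $\cU$. Let $\cU_x$ and $\cU_{x'}$ be the relatively closed subsets for which the half-space contains $x$ and $x'$, respectively. Suppose that they are disjoint. Since $\cU$ is connected, $\cU_x\cup\cU_{x'}=\cU$ holds if and only if one of the two sets equals $\cU$, and they cannot both do so. This means that
\[
1-J_\Sigma(\eta\cup\{x,x'\})=(1-J_\Sigma(\eta\cup x))+(1-J_\Sigma(\eta\cup x')),
\]
that is, $D_{x,x'}J_\Sigma(\eta)=0$. The claim follows.

\emph{Step 2 -- passing to Macbeath regions.} Suppose that a half-space as in Step 1 exists. If the cap it cuts from $K$ has volume less than $1/n$, enlarge it to the parallel cap of volume $1/n$. Call the resulting cap $Q$. By Lemma \ref{lem:basic}(a) and \eqref{eq:half}, every $y\in Q^*$ satisfies $Q\subset R(y)$ and $1/|Q|\leq\min\{n,2/m(y)\}$, and belongs to
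\[
V:=\{y\in K:y\notin[\eta]\text{ or }m(y)\leq2/n\}.
\]
Since $|Q^*|=2^{-d}|Q|$, we conclude that
\begin{equation}\label{eq:witness}
1\leq2^d\int_V\one\{\Sigma\cup\{x,x'\}\subset R(y)\}\min\{n,2/m(y)\}\,\dint y.
\end{equation}
In case (b), $f$ is the sum of the $J_\Sigma$ with $\#\Sigma=j+1$, and we sum \eqref{eq:witness} over $\Sigma$. In case (a), $f(\eta)=n-n\int_KJ_{\{z\}}(\eta\cup z)\psi(z)\,\dint z$. Here we apply Step 1 to $\eta\cup z$, integrate \eqref{eq:witness} over $z$ and use $|R(y)|\lesssim m(y)$. In both cases,
\begin{equation}\label{eq:pointwise}
|D_{x,x'}f(\eta)|\lesssim n\int_V\one\{x,x'\in R(y)\}\,\big(2+\#(\eta\cap R(y))\big)^d\,\dint y,
\end{equation}
and the right-hand side with $x'=x$ bounds $|D_xf(\eta)|$.

\emph{Step 3 -- moments.} Let $\eta$ be admissible. By John's theorem, there are affine coordinates centred at $y$ in which each of the $2^d$ orthants meets $y+M(y)$ in a set of volume $\gtrsim m(y)$. If every orthant contains a point of $\eta$, then $y\in[\eta]$. Hence $\PP(y\in V)\lesssim e^{-cnm(y)}$. The binomial moment bound gives $\|(2+\#(\eta\cap R(y)))^d\|_8\lesssim(1+nm(y))^d$. The lemma now follows from \eqref{eq:pointwise} by the inequalities of Minkowski and Cauchy--Schwarz.
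\end{proof}

\begin{lemma}\label{lem:g}
The operator $\cK$ has norm $\lesssim1$ on $L^2(\nu)$. We have $\int g^p\,\dint\nu\lesssim N$ for $p\in\{1,2\}$, and also for $p=3$ if $d\leq3$. If $d\geq3$ and $p_d:=2+2/(d-2)$, then
\begin{equation}\label{eq:weak}
\nu\{g>a\}\lesssim Na^{-p_d}\qquad\text{for all }a>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $A^*$ be the adjoint of $A$ with respect to Lebesgue measure. For $h\geq0$,
\[
\cK h\lesssim A^*\big((nm)^2e^{-c_1nm}Ah\big)\lesssim A^*Ah.
\]
As $q_d<2$, the first claim follows from Theorem \ref{thm:Hardy}.

Next, $g=C_1A^*\omega$ with the bounded function $\omega:=nm\,e^{-c_1nm}$. By \eqref{eq:BL} and $v\asymp m$,
\begin{equation}\label{eq:omega}
|\{\omega>t\}|\lesssim(1+|\ln t|)^d\,N/n\qquad\text{for }t>0.
\end{equation}
Hence $\int_K\omega^p\lesssim N/n$ for $p\geq1$. The operator $A$ is bounded on $L^\infty$ and on $L^2$, and on $L^{3/2}$ if $d\leq3$. By duality we obtain the moment bounds.

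Finally, $p_d$ is the conjugate exponent of $q_d$. For $E=\{g>a\}$, \eqref{eq:restricted} and \eqref{eq:omega} give
\[
a|E|\leq\int_Eg=C_1\int_0^{\sup\omega}\int_{\{\omega>t\}}A\one_E(y)\,\dint y\,\dint t\lesssim|E|^{1/q_d}(N/n)^{1/p_d}.
\]
This proves \eqref{eq:weak}.
\end{proof}

\subsection{A lower variance bound}

In case (b) the bound $\Var F\gtrsim N$ is the second inequality in \eqref{eq:BR}. For case (a) we use the following lemma. The \emph{depth} of a point in a cap is its distance from the supporting hyperplane of $K$ with the same outer normal as the cap.

\begin{lemma}\label{lem:increment}
Let $Q$ be a cap with $|Q|\asymp1/n$ and maximal depth $h$, and let $x\in Q$ have depth at most $h/4$. Then, for $\eta=\{X_1,\ldots,X_{n-1}\}$,
\[
\EE\,\big|Q\cap([\eta\cup x]\setminus[\eta])\big|\gtrsim1/n.
\]
\end{lemma}

\begin{proof}
Let $L$ be the part of $Q$ at depth at least $h/2$. A homothety centred at a point of depth $h$ shows that $|L|\geq2^{-d}|Q|$. Hence, with probability $\gtrsim1$, exactly $d$ points of $\eta$ lie in $Q$ and all of them lie in $L$. Given this event, they are independent with density $\gtrsim1/|L|$ on $L$. By Busemann's random simplex inequality, the simplex they span with $x$ has expected volume $\gtrsim|L|$. Shrink this simplex towards $x$ by the factor $1/4$. The result lies in $Q\cap[\eta\cup x]$ at depth at most $7h/16$, so it is disjoint from $[\eta]$.
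\end{proof}

Put $u(x):=\EE D_xf(X_1,\ldots,X_{n-1})$, so that $0\leq u\leq g$. Let $v(x)<1/n$, and let $Q$ be the cap of volume $4^d/n$ parallel to a minimal cap of $x$. The part of $Q$ at depth at most $h/4$ has volume at least $1/n$, and therefore contains $x$. By Lemma \ref{lem:increment}, $u\gtrsim1$ on $K\setminus K_{1/n}$. The variables $\EE[F\,|\,X_i]-\EE F$ are the projections of $F-\EE F$ onto mutually orthogonal subspaces. Together with Lemma \ref{lem:g} this gives
\[
\Var F\geq n\Var u(X_1)\geq\int u^2\,\dint\nu-\frac1n\Big(\int g\,\dint\nu\Big)^2\geq cN-\frac{CN^2}n.
\]
By \eqref{eq:BL}, $N/n\lesssim n^{-2/(d+1)}$. Thus $\Var F\gtrsim N$ for $n\geq n_0$.

\subsection{Completion of the proof}

The Efron--Stein inequality and Lemma \ref{lem:g} give $\Var F\leq\int g^2\,\dint\nu\lesssim N$. Hence $\sigma:=\sqrt{\Var F}\asymp\sqrt N$. By Lemmas \ref{lem:diff} and \ref{lem:g}, Theorem \ref{thm:Stein} applies to $(F-\EE F)/\sigma$, with the functions $g/\sigma$ and $k/\sigma$ and with $\eps=N^{-1/2}\geq n^{-1/2}$. We obtain
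\begin{equation}\label{eq:final}
\Delta(F)\lesssim N^{-1/2}+\int\min\{g^2/N,\ g^3/N^{3/2}\}\,\dint\nu.
\end{equation}
For $d\leq3$ the right-hand side is $\lesssim N^{-1/2}$ by Lemma \ref{lem:g}. For $d\geq4$ we have $2<p_d\leq3$, with $p_d=3$ only for $d=4$. By \eqref{eq:weak}, the integral is
\[
\lesssim N^{-3/2}\int g^2\,\dint\nu+N^{-1/2}\int_1^{\sqrt N}a^{2-p_d}\,\dint a+\int_{\sqrt N}^\infty a^{1-p_d}\,\dint a\lesssim r_d(N).
\]
Finally, $N\gtrsim(\ln n)^{d-1}$ by \eqref{eq:BL}, so the convergence is uniform in $K$. \qed

\section{Proof of the remaining results}\label{sec:rest}

\subsection{Polytopes and smooth bodies}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Constants may now depend on $K$. We have $N\gtrsim(\ln n)^{d-1}$ in general, and $N\asymp n^{(d-1)/(d+1)}$ for bodies of class $C_+^2$, see \cite{BaranySurvey}. In view of \eqref{eq:final}, it is enough to show that $\int g^3\,\dint\nu\lesssim N$.

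Let $K=\bigcap_i\{\ell_i\geq0\}$ be a polytope, where $\ell_i$ is affine with linear part $a_i$. Then $M(y)=\{w:|a_i\cdot w|\leq\ell_i(y)\text{ for all }i\}$. Choose a set $I$ of $d$ indices that maximizes $|\det(a_i/\ell_i(y))_{i\in I}|$. By Cramer's rule, the parallelotope $\Pi$ defined by the inequalities with $i\in I$ satisfies $M(y)\subset\Pi\subset dM(y)$. Hence $|Ah(y)|$ is bounded by a constant times the strong maximal function of $h$ in the coordinates $(a_i\cdot x)_{i\in I}$. There are finitely many choices of $I$, so $A$ is bounded on $L^{3/2}$. We conclude as in Lemma \ref{lem:g}.

Let $K$ be of class $C_+^2$ and let $t$ be the distance from $y$ to $\bd K$. Comparison with inner and outer rolling balls gives $m(y)\gtrsim t^{(d+1)/2}$ and $M(y)\subset C\sqrt t\,B_2^d$. Thus, if $x\in R(y)$ and $m(y)\leq s$, then $t\lesssim s^{2/(d+1)}$ and $\|x-y\|\lesssim s^{1/(d+1)}$. For fixed $x$, these points $y$ form a set of volume $\lesssim s$. It follows that $g\lesssim1$, and so $\int g^3\,\dint\nu\lesssim\int g^2\,\dint\nu\lesssim N$.
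\end{proof}

\subsection{Optimality of the rates}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
A standardized face number takes its values in a translated lattice of span $1/\sigma\asymp N^{-1/2}$. Its distribution function is constant between lattice points. Hence both distances from $Z$ are $\gtrsim N^{-1/2}$.

Now let $d\geq4$ and $p=p_d$. By affine invariance we may take
\[
K=\{(y,s)\in\RR^{d-1}\times\RR:\|y\|\leq s\leq1\}.
\]
Normalizing its volume affects only constants. Let $f(\eta)=n|[\eta]|$ and let $u$ be as in Section \ref{sec:proof}.

\emph{Step 1 -- the wet part.} For $x=(y,s)\in K$, the region $M(x)$ contains $M_{K^s}(x)$ and $\min\{1,(1-s)/s\}\,x$. So $m(x)\gtrsim\min\{s,1-s\}\,m_{K^s}(x)$. Applying \eqref{eq:wet} to the sections, we get
\[
|\{m\leq t\}|\lesssim\int_0^1\big(t/\min\{s,1-s\}\big)^{2/d}\,\dint s\lesssim t^{2/d}.
\]
Hence $N\lesssim n^{(d-2)/d}$.

\emph{Step 2 -- points lying in many caps.} Put $\rho:=n^{-1/d}$. For $\xi\in\mathbb S^{d-2}$ let $Q_\xi:=\{(y,s)\in K:s-\xi\cdot y\leq\rho^2\}$. The section of this cap at height $s$ has volume $\lesssim\rho^2(\rho^2s)^{(d-2)/2}$, and this is the exact order for $s\geq1/2$. Thus $|Q_\xi|\asymp1/n$ and $|Q_\xi\cap\{s<b_0\}|\lesssim b_0^{d/2}/n$. If the constant $b_0>0$ is small enough, the conclusion of Lemma \ref{lem:increment} therefore holds with $Q_\xi':=Q_\xi\cap\{s\geq b_0\}$ in place of $Q_\xi$. The identity
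\[
s-\xi\cdot y=s-\|y\|+\tfrac12\|y\|\,\big\|\xi-y/\|y\|\big\|^2
\]
shows that $Q_\xi'$ and $Q_{\xi'}'$ are disjoint if $\|\xi-\xi'\|>4\rho/\sqrt{b_0}$.

Let $\rho^2\leq b\leq1/2$, and consider the points $x=(y,s)\in K$ with $b\leq s\leq2b$ and $s-\|y\|\leq\rho^2/8$. They form a set of volume $\asymp b^{d-1}\rho^2$. Such a point satisfies $s-\xi\cdot y\leq\rho^2/4$ whenever $\|\xi-y/\|y\|\|\leq\rho/\sqrt{8b}$. Among these $\xi$ we can select $\gtrsim b^{-(d-2)/2}$ directions for which the sets $Q'_\xi$ are pairwise disjoint. Consequently $u(x)\gtrsim b^{-(d-2)/2}$. Choosing $b\asymp a^{-2/(d-2)}$, we obtain
\begin{equation}\label{eq:lower}
\nu\{u>a\}\gtrsim n^{(d-2)/d}\,a^{-p}\qquad\text{for }1\leq a\leq c\,n^{(d-2)/d}.
\end{equation}
As $u\leq g$, comparison with \eqref{eq:weak} at $a=1$ and Step 1 give $N\asymp n^{(d-2)/d}$.

\emph{Step 3 -- a truncated third moment.} From now on $F$ is centred, and $F,f,u,g$ are divided by $\sigma$. Put $\kappa:=N^{1-p/2}=N^{-1/(d-2)}$. By \eqref{eq:weak} and \eqref{eq:lower},
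\[
\nu\{g>a\}\lesssim\kappa a^{-p}\quad(a>0),\qquad\nu\{u>a\}\gtrsim\kappa a^{-p}\quad(1/\sigma\leq a\leq1).
\]
Let $G:=\{g\leq\gamma\}$ with $\gamma\in(0,1)$. Then $\int_Gg^4\,\dint\nu\lesssim\kappa\gamma^{4-p}$. Moreover, $\nu(G\cap\{u>a\})\gtrsim\kappa a^{-p}$ for $1/\sigma\leq a\leq c\gamma$, and so $\int_Gu^3\,\dint\nu\gtrsim\kappa\int_{1/\sigma}^{c\gamma}a^{2-p}\,\dint a$. Fixing $\gamma$ small enough, we find for all large $n$ that
\begin{equation}\label{eq:third}
\int_G(u^3-g^4)\,\dint\nu\gtrsim r_d(N).
\end{equation}

\emph{Step 4 -- skewness.} We use the notation from the proof of Theorem \ref{thm:Stein}, with $\eps=N^{-1/2}$. For $0\leq t\leq1$,
\[
-\operatorname{Re}\tau(t)=\sum_i\EE\int w_i\,(1-\cos t\delta_i)\,\dint\mu=\sum_i\EE\int\bar u_i\,(1-\cos tu_i)\,\dint\mu+O(\eps).
\]
Indeed, we have $1-\cos a\leq a^2$ and $|\cos(a-b)-\cos a|\leq|ab|+b^2$. So, by \eqref{eq:envelope}, replacing first $w_i$ by $\bar u_i$ and then $\delta_i$ by $u_i$ costs $\lesssim\bar g\int g^2\,\dint\nu\lesssim\eps$.

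Since the volume is monotone, $u_i,\bar u_i\geq0$. We may therefore restrict the last integral to $G$ and use $1-\cos tu_i\geq\frac{t^2}2(u_i^2-u_i^3)$. Jensen's inequality gives $\EE[\bar u_iu_i^2]\geq\EE\bar u_i^3\geq u^3$, and H\"older's inequality gives $\EE[\bar u_iu_i^3]\leq g^4$. By \eqref{eq:third},
\[
-\operatorname{Re}\tau(t)\geq ct^2r_d(N)-CN^{-1/2}.
\]
For $d\geq4$ we have $N^{-1/2}=o(r_d(N))$. Hence $\operatorname{Im}\Theta(t)\leq-c\,r_d(N)$ for $t\in[1/2,1]$ and large $n$. By \eqref{eq:ODE}, $|\Theta(t)+t^2/2|\leq\ell\to0$ on this interval. Now \eqref{eq:phi} yields
\[
\EE\sin(tF)\leq-c\,r_d(N)\qquad\text{for }t\in[1/2,1].
\]
Let $h(x):=\int\beta(t)\sin(tx)\,\dint t$, where $\beta$ is a smooth probability density supported in $[1/2,1]$. Then $h$ is an odd Schwartz function and $|\EE h(F)-\EE h(Z)|\gtrsim r_d(N)$. The left-hand side is at most $\|h'\|_{L^\infty}$ times the Wasserstein distance, and at most $\|h'\|_{L^1}$ times the Kolmogorov distance. The upper bounds are part of Theorem \ref{thm:main}.
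\end{proof}

\subsection{General weights, non-Euclidean geometries and dual volumes}

\begin{proof}[Proof of Corollary \ref{cor:weights}]
Choose a convex body $L\subset\interior K$ outside which both weights are bounded, and replace each weight on $L$ by its average over $L$. The new weights belong to some $\cW_\Lambda(K)$. Let $F'$ be the corresponding functional, and couple the two samples so that their points outside $L$ coincide.

Fix finitely many small balls in $K\setminus L$ such that any choice of one point from each has a convex hull containing $L$. With probability at least $1-Ce^{-cn}$ every ball contains a sample point. In that case the two polytopes coincide and contain $L$, so that $F=F'$. As $0\leq F,F'\leq n$ and $\Var F'\gtrsim1$, the means and variances of $F$ and $F'$ differ by exponentially small amounts, and $\Delta(F)\leq\Delta(F')+Ce^{-cn}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:nonE} and \ref{thm:dual}]
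We use the reduction from \cite[Section 5]{BT}. The gnomonic projections preserve convex hulls. They map the spherical and the hyperbolic volume to the measures with densities $(1+\|x\|^2)^{-(d+1)/2}$ and $(1-\|x\|^2)^{-(d+1)/2}$, respectively. The Busemann and Holmes--Thompson volumes also have positive continuous densities. After normalization and a dilation to volume one, all these densities belong to $\cW(\overline K)$, and Corollary \ref{cor:weights} applies with $\varphi=\psi$. For dual volumes, apply it with $\varphi$ constant and $\psi$ proportional to $\|x\|^{j-d}$.
\end{proof}

\end{document}
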